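\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\vpi}{\varphi}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}

\begin{document}

\title[Generic smoothness and stable singularities]
{Generic smoothness and stable singularities for subelliptic
Monge-Amp\`ere equations}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study how often a convex solution of $\det D^2u=k\geq0$ is smooth at an
isolated zero of $k$, with no assumption on its Hessian. At a nondegenerate
zero in the plane, the boundary data giving a singular solution have
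codimension exactly two. For the Weyl problem with nonnegative curvature and
nondegenerate zeros, the isometric embedding is generically $C^\infty$. At
zeros of higher order generic smoothness fails: in every dimension there is
a positive definite polynomial $k$ for which an open set of boundary data
gives singular solutions.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the interior smoothness of solutions of
\begin{equation}\label{MA}
\det D^2u=k\quad\text{in }\Omega\subset\rr^d,\qquad u=\vpi\quad\text{on }\p\Omega,
\end{equation}
where $\Omega$ is bounded and strictly convex, $k$ is bounded and
nonnegative, and $\vpi$ is continuous. There is a unique convex solution
$u_\vpi$ in the sense of Alexandrov. If $k$ is smooth, a strictly convex
solution is smooth where $k>0$. At a zero of $k$ this can fail, even in the
simplest case: in the plane,
\begin{equation}\label{cubic}
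U_0(x)=|x|^3/\sqrt{18}\qquad\text{solves}\qquad \det D^2U_0=|x|^2 .
\end{equation}

The known smoothness theorems exclude \eqref{cubic} by a hypothesis on the
solution. For $d=2$ and $k$ comparable to $x_1^{2\ell}+Ax_2^{2n}$, with
$\ell\leq n$ and $A\geq0$, Guan \cite{Guan} proved that a $C^{1,1}$ solution
with $u_{22}\geq c>0$ is $C^\infty$. Under the same hypothesis Chen, Li and Xu
\cite{CLX} showed that $u$ is in the Gevrey class $G^{\ell+1}$ when $k$ is.
For $k$ comparable to $|x|^{2\ell}$, Guan and Sawyer \cite{GS} weakened the
hypothesis to $\Delta u\geq c>0$. Conditional results in higher dimensions are
due to Rios, Sawyer and Wheeden \cite{RSW}. For $k=|x|^\alpha$ in the plane,
$\alpha>0$, Daskalopoulos and Savin \cite{DS} proved that a solution either has
$D^2u(0)\neq0$ or separates from its tangent plane like $|x|^{2+\alpha/2}$.
They also showed that the radial solution passes to the first alternative
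when a small multiple of $\cos2\theta$ is added to its boundary values.

Much of this work comes from the Weyl problem of embedding $(S^2,g)$
isometrically in $\rr^3$. For smooth $g$ with Gauss curvature $K>0$ there is
a smooth embedding \cite{Nir,Pog}. For $K\geq0$, Guan and Li \cite{GL} and
Hong and Zuily \cite{HZ} obtained a $C^{1,1}$ embedding, and Iaia \cite{Iaia}
found analytic metrics, with a single zero of $K$, whose embedding is not
$C^3$. When the zeros of $K$ are nondegenerate the embedding is $C^{2,1}$, by
work of Jiang \cite{Jiang} and of Li and Su \cite{LS}. See also \cite{Sharp}
on the optimal regularity in this problem.

These results leave open whether smoothness is the rule or the exception,
that is, how large the set of data is for which the hypothesis on the Hessian
holds. We answer this for nondegenerate zeros in the plane, and we show that
the answer changes for zeros of high order.

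A zero of a smooth nonnegative function is called \emph{nondegenerate} if the
Hessian is positive definite there. As usual $f\in G^\sigma$ means that
$|\p^\nu f|\leq C^{|\nu|+1}(|\nu|!)^\sigma$ on each compact set. A solution is
\emph{singular at $p$} if it is not $C^\infty$ in any neighborhood of $p$.
Our main results are the following three theorems.

\begin{thm}\label{main}
Let $\Omega\subset\rr^2$ be a bounded convex domain whose boundary is smooth
with positive curvature. There is a two-dimensional space
$E\subset C^\infty(\p\Omega)$, depending only on $\Omega$, with the following
property. Let $k\in C^\infty(\Omega)$ be bounded and nonnegative with only
nondegenerate zeros, and let $p$ be one of them. Then for every
$\vpi\in C(\p\Omega)$ there is exactly one $\psi\in E$ such that
$u_{\vpi+\psi}$ is singular at $p$, and $\psi$ depends continuously on $\vpi$.
The singular solution satisfies, with an affine function $l$,
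\begin{equation}\label{asym}
u-l=\Big(\frac{\sqrt2}{3\sqrt{\det D^2k(p)}}+o(1)\Big)\,k^{3/2}
\qquad\text{as }x\to p .
\end{equation}
\end{thm}

For a disc, $E$ is spanned by $\cos2\theta$ and $\sin2\theta$. The theorem says
that the data which are singular at $p$ form a continuous graph of codimension
two.

\begin{cor}\label{cor}
If in addition $k$ has finitely many zeros, then $u_\vpi\in C^\infty(\Omega)$
for an open dense set of $\vpi$, in $C(\p\Omega)$ as well as in
$C^\infty(\p\Omega)$. For these data $u_\vpi\in G^2(\Omega)$ whenever
$k\in G^2(\Omega)$.
\end{cor}

\begin{thm}\label{weyl}
Let $\mathcal M$ be the set of smooth metrics on $S^2$ whose curvature is
nonnegative and has only nondegenerate zeros, with the $C^\infty$ topology.
The metrics which have a $C^\infty$ isometric embedding in $\rr^3$ form an open
subset of $\mathcal M$. Every $g\in\mathcal M$ is a limit of metrics in this
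subset which coincide with $g$ near the zeros of its curvature and have
positive curvature at all other points.
\end{thm}

\begin{thm}\label{stable}
{\rm(i)} For every $d\geq2$ there are a positive definite homogeneous
polynomial $P$ on $\rr^d$, a function $\vpi_0\in C^\infty(\p B_1)$ and $\eps>0$
such that the solution of \eqref{MA} in the unit ball $B_1$ is singular at the
origin whenever
\[
|k-P|\leq\eps P\quad\text{in }B_1,\qquad |\vpi-\vpi_0|\leq\eps\quad\text{on }\p B_1 .
\]

{\rm(ii)} There is a smooth metric $g_0$ on $S^2$ whose curvature is comparable
to $\operatorname{dist}(\cdot,p)^\alpha$, for a point $p$ and an even integer
$\alpha$, with the following property. No metric close enough to $g_0$ in
$C^\infty$, whose curvature vanishes to order $\alpha$ at $p$, has a $C^\infty$
isometric embedding in $\rr^3$.
\end{thm}

\begin{rmk}
For $d=2$ the polynomial $P$ satisfies the assumptions made on $k$ in
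\cite{Guan,GS,CLX}. So in the generality of those papers the hypothesis on the
Hessian cannot be removed, even for generic data. For $\ell=n=1$ and $A>0$ it
holds outside a set of codimension two.
\end{rmk}

\begin{rmk}
The degree of $P$ given by our proof is large, and we do not know the least
degree for which stable singularities exist. We also do not know whether
generic smoothness holds at nondegenerate zeros when $d\geq3$.
\end{rmk}

The proof of Theorem \ref{main} compares two counts of zeros. Two singular
solutions have the same leading term, and we show that their difference, less
its tangent plane, must vanish at six points of $\p\Omega$ or more. The space
$E$ is chosen so that this is impossible. The alternative between smooth and
cubic behavior on which this rests is in essence known
\cite{Guan,GS,DS,Jiang,LS}. We prove it in the uniform form that we need. For
Theorem \ref{stable} we construct a homogeneous solution whose level sets are
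close to a simplex. A simplex can be deformed, keeping its normals, only by
translations and dilations, and this produces a large spectral gap for the
linearized equation.

Section \ref{s2} treats the quasi-linear equation given by the partial Legendre
transformation. Theorems \ref{main}, \ref{weyl} and \ref{stable} are proved in
Sections \ref{s3}, \ref{s4} and \ref{s5}. The proofs of four technical lemmas
are collected in Section \ref{s6}. We write $a\approx b$ when $a/b$ lies between
two positive constants, and refer to \cite{Fig,Gut} for the basic theory of
Alexandrov solutions.

\section{Regularity of quasi-linear subelliptic equations}\label{s2}

The following statement is a variant of results in \cite{Guan,GS}. It is
arranged to cover both \eqref{MA} and the Weyl problem.

\begin{thm}\label{quasi}
Let $W=(w,V)$ be a Lipschitz map from a disc $B$, centered at the origin of the
$(s,t)$-plane, to $\rr\times\rr^N$. Suppose that $W$ is smooth in
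$B\setminus\{0\}$ and satisfies there
\begin{equation}\label{sys}
w_{ss}+(\kappa w_t)_t=0,\qquad \nabla V=\mathcal A(W,\nabla w),\qquad
\kappa=a_1(W)^2+a_2(W)^2\geq cs^2,
\end{equation}
where $\mathcal A,a_1,a_2$ are smooth and $c>0$. Then $W\in C^\infty(B)$.
\end{thm}

Let $\Delta_j$, $j\geq1$, be the Littlewood--Paley operators on $\rr^2$. They
are convolutions with Schwartz functions $\zeta_j=4^j\zeta(2^j\cdot)$ whose
spectrum lies in $\{2^{j-1}\leq|\xi|\leq2^{j+1}\}$. We write $\|\cdot\|$ for the
$L^2$ norm, and $B^\sigma$ for the space of $f\in L^2$ with
$\|\Delta_jf\|\leq C2^{-j\sigma}$. For $\sigma>0$, the class
$L^\infty\cap B^\sigma_{\rm loc}$ is stable under composition with smooth
functions. We need a commutator estimate, which is proved in Section \ref{s6}.

\begin{lem}\label{comm}
Let $a,f$ be Lipschitz functions on $\rr^2$ such that $f$, and $a$ minus a
constant, belong to $B^\sigma$, $\sigma\geq1$. Then for $m=1,2$ the function
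\[
R_m(x)=\int\zeta_j(y)\big(a(x-y)-a(x)\big)^mf_t(x-y)\,dy
\]
satisfies $\|R_m\|\leq C2^{-j(\sigma+m-1)}$, with $C$ independent of $j$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{quasi}]
We have $W\in B^1_{\rm loc}$. It is enough to show that
$W\in B^\sigma_{\rm loc}$, $\sigma\geq1$, implies
$W\in B^{\sigma+1/2}_{\rm loc}$.

Take cutoff functions $\chi,\tilde\chi\in C_0^\infty(B)$ with $\chi=1$ near $0$
and $\tilde\chi=1$ near the support of $\chi$. Set $f=\chi w$,
$b_0=1-\tilde\chi$, $b_i=\tilde\chi a_i(W)$ for $i=1,2$, and
$\tilde\kappa=\sum b_i^2\geq c\min(1,s^2)$. Since $\nabla w$ is bounded, the
first equation in \eqref{sys} holds weakly across the origin. Hence
\[
F=f_{ss}+(\tilde\kappa f_t)_t\in C_0^\infty(\rr^2).
\]
Let $f_j=\Delta_jf$, and let $R_m^i$ be the functions of Lemma \ref{comm} for
$a=b_i$. Then $\Delta_j(b_i^2f_t)=b_i^2\p_tf_j+2b_iR_1^i+R_2^i$, so that
\[
\|\p_sf_j\|^2+\sum_i\|b_i\p_tf_j\|^2
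=-\sum_i\Big(2(R_1^i,b_i\p_tf_j)+(R_2^i,\p_tf_j)\Big)-(\Delta_jF,f_j).
\]
As $\|\p_tf_j\|\leq C2^{j(1-\sigma)}$, Lemma \ref{comm} shows that the left side
is at most $C2^{-2j\sigma}$.

For $|\tau|\geq1$ and $v\in H^1(\rr)$, Poincar\'e's inequality on
$\{|s|<2|\tau|^{-1/2}\}$ gives
$|\tau|\int|v|^2\leq C\int(|v'|^2+\min(1,s^2)\tau^2|v|^2)$. By the Fourier
transform in $t$,
\[
\|f_j\|_{H^{1/2}}^2\leq C\big(\|\p_sf_j\|^2+\|\tilde\kappa^{1/2}\p_tf_j\|^2+\|f_j\|^2\big)
\leq C2^{-2j\sigma}.
\]
Thus $w\in B_{\rm loc}^{\sigma+1/2}$. Then
$\nabla V=\mathcal A(W,\nabla w)\in B_{\rm loc}^{\sigma-1/2}$, which completes
the induction.
\end{proof}

\section{Generic smoothness of solutions for Monge-Amp\`ere equations}\label{s3}

In this section we prove Theorem \ref{main}. We first consider a convex
solution of $\det D^2u=k$ in a disc $B$ centered at the origin, where
\begin{equation}\label{H}
A^{-1}|x|^2\leq k(x)\leq A|x|^2,\qquad
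|k(x)-k(x')|\leq A(|x|+|x'|)^{2-\gamma}|x-x'|^\gamma
\end{equation}
for some $A\geq1$ and $0<\gamma<1$. After shrinking $B$ and enlarging $A$, we
may suppose that $k$ is defined and satisfies \eqref{H} on all of $\rr^2$.

By Alexandrov's theorem for the plane, $u$ is strictly convex. By Caffarelli's
estimates \cite{Caf1} it is $C^2$ away from the origin. The measure $k\,dx$ is
doubling on convex sets, so $u$ is $C^1$ and the theory of sections applies
\cite{Caf2,Gut}. Let $l$ be the tangent plane of $u$ at $x_0$, let
$S=S_h(x_0)=\{u<l+h\}\Subset B$, and put $R=\sup_S|x|$. With constants and
$\gamma_0>0$ depending only on $A$, we have
\begin{gather}
x_0-c(S-x_0)\subset S,\qquad h\approx|S|R,\label{S1}\\
u-l\leq Ch\,\theta^{1+\gamma_0}\quad\text{on }x_0+\theta(S-x_0),\quad0<\theta<1.\label{S2}
\end{gather}
The second relation in \eqref{S1} is $h^2\approx|S|\int_Sk$ combined with
$\int_Sk\approx|S|R^2$. For a unit vector $e$, let $b=b(S,e)$ be the length of
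the chord of $S$ through $x_0$ parallel to $e$.

The next two lemmas are proved in Section \ref{s6}.

\begin{lem}\label{thin}
There is $\eps_0>0$ such that $u_{ee}(x_0)\approx h/b^2$ whenever $x_0\neq0$
and $b\leq\eps_0R$. All constants depend only on $A$ and $\gamma$.
\end{lem}

\begin{lem}\label{liouville}
The function $U_0$ in \eqref{cubic} is the only convex solution of
$\det D^2u=|x|^2$ in $\rr^2$ with $u\approx|x|^3$.
\end{lem}

We call a direction $e$ \emph{thin} for $u$ if $b<\eps_0R$ for some section
$S_h(0)\Subset B$. Sections depend continuously on the solution. Hence, for
fixed $A$, $\gamma$ and $B$, \emph{thinness is an open condition on the pair
$(u,e)$}, with respect to uniform convergence of $u$.

\begin{prop}\label{dich}
Assume \eqref{H}, and let $k=Q+o(|x|^2)$ with $Q$ a quadratic form.
\begin{enumerate}
\item[(a)] If $e$ is thin, then $|D^2u|\leq C$ and $u_{ee}\geq c>0$ in a
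punctured neighborhood of $0$.
\item[(b)] If no direction is thin, then $D^2u=\lambda D^2(Q^{3/2})+o(|x|)$,
where $\lambda=\frac{\sqrt2}{3}(\det D^2Q)^{-1/2}$. In particular $u$ is not
$C^3$ near $0$.
\item[(c)] If $k$ is smooth, then $u$ is smooth if and only if it has a thin
direction. In that case the kernel of $D^2u(0)$ is a line, and it is the only
direction which is not thin.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume $u(0)=0$ and $\nabla u(0)=0$.

(a) The inequality $b<\eps_0R$ persists for $S_h(x_0)$ and $e'$, if $x_0$ is
near $0$ and $e'$ is near $e$. By Lemma \ref{thin}, $u_{e'e'}(x_0)$ is bounded
above and below. Upper bounds in two directions control the nonnegative matrix
$D^2u(x_0)$.

(b) By \eqref{S1}, each small section $S_h(0)$ contains a disc of radius $cR$
about $0$, and $h\approx R^3$. So $u\approx|x|^3$, which is impossible for a
$C^3$ function. By a linear change of variables we reduce to $Q=|x|^2$. By
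Lemma \ref{liouville}, $r^{-3}u(rx)\to U_0$ locally uniformly as $r\to0$. The
functions $r^{-2}k(rx)$ satisfy \eqref{H}, so by \cite{Caf1} the convergence
holds in $C^2_{\rm loc}(\rr^2\setminus\{0\})$. This proves (b).

(c) Suppose, after a rotation, that $e_2$ is thin. By (a), the partial
Legendre transformation $(s,t)=(x_1,u_2)$ is bi-Lipschitz near $0$. Regard
$w=x_2$, $z=u_1$ and $\kappa=k$ as functions of $(s,t)$. Away from the origin,
\begin{equation}\label{leg}
u_{22}=\frac1{w_t},\quad u_{12}=-\frac{w_s}{w_t},\quad
u_{11}=\kappa w_t+\frac{w_s^2}{w_t},\quad z_s=\kappa w_t,\quad z_t=-w_s .
\end{equation}
In particular $w_{ss}+(\kappa w_t)_t=0$. By the Morse lemma, $k$ is locally a
sum of two squares of smooth functions. Theorem \ref{quasi} with $V=(s,z)$
shows that $w$ and $z$ are smooth. As $w_t\geq c$, the gradient
$\nabla u=(z,t)$ is a smooth function of $x$.

Conversely, let $u$ be smooth. It has a thin direction by (b), so $D^2u(0)$
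has rank one and its kernel is not thin, by (a). If $u_{ee}(0)>0$, then
$b\approx h^{1/2}$ while $R/h^{1/2}\to\infty$ as $h\to0$. So $e$ is thin.
\end{proof}

We now come to the two counts of zeros. The first is also proved in
Section \ref{s6}.

\begin{lem}\label{six}
Let $v$ be continuous on a closed topological disc $D$, and suppose that every
component of $\{v\neq0\}$ meets $\p D$. In coordinates $x$ centered at an
interior point, suppose that $v$ is $C^{1,1}$ near $0$, that $v(0)=0$ and
$|\nabla v|\leq C|x|^2$, and that
\[
a^{ij}v_{ij}+b^iv_i=0,\qquad (a^{ij})=|x|^{-1}\cof D^2|x|^3+o(1),\qquad b^i=O(1).
\]
If $v$ does not vanish identically near $0$, then it has at least six zeros on
$\p D$.
\end{lem}

\begin{lem}\label{four}
Let $\Omega$ be as in Theorem \ref{main}. There are
$f_3,f_4\in C^\infty(\p\Omega)$ such that every nontrivial linear combination
of $1,x_1,x_2,f_3,f_4$ has at most four zeros on $\p\Omega$, counted with
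multiplicity.
\end{lem}

\begin{proof}
Place the origin at the centroid of $\Omega$ and parametrize $\p\Omega$
counterclockwise by $x(\theta)$. The functions $J=\det(x,x')$ and
$\rho=\det(x',x'')/J^2$ are positive, and $(x'/J)'=-\rho x$. Consider the
periodic Sturm--Liouville operator $\mathcal Lf=-\rho^{-1}(f'/J)'$, with
eigenvalues $0=\lambda_0<\lambda_1\leq\lambda_2<\lambda_3\leq\lambda_4<\cdots$.
The eigenfunctions for $\lambda_{2j-1}$ and $\lambda_{2j}$ have exactly $2j$
zeros, all simple. Since $x_1$ and $x_2$ are eigenfunctions with two zeros, the
first three eigenfunctions are $1,x_1,x_2$. Let $f_3,f_4$ be the next two.

We conclude by Sturm's classical argument. Suppose that a nontrivial
combination $f$ has five zeros, counted with multiplicity. By Rolle's theorem
so has $\mathcal L^mf$ for every $m$. If $\lambda>0$ is the largest eigenvalue
occurring in $f$, then $\lambda^{-m}\mathcal L^mf$ converges in $C^\infty$ to an
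eigenfunction with at most four zeros, all simple. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $E$ be the span of $f_3$ and $f_4$. Take $p=0$ and fix a disc
$B\Subset\Omega$ on which \eqref{H} holds. Formula \eqref{asym} follows from
Proposition \ref{dich}.

\step1 \emph{Uniqueness.} Suppose that $u=u_{\vpi+\psi}$ and
$u'=u_{\vpi+\psi'}$ are singular at $0$, with $\psi\neq\psi'$. Let $v=u-u'-l$,
where $l$ is the tangent plane of $u-u'$ at $0$. By Lemma \ref{four}, $v$ has at
most four zeros on $\p\Omega$. In the connected set $\{k>0\}$ it solves the
elliptic equation
\[
\big(\cof(D^2u+D^2u')\big)^{ij}v_{ij}=0,
\]
whose coefficients are smooth. By unique continuation, $v$ does not vanish
identically near $0$. By the comparison principle for $u$ and $u'+l$, every
component of $\{v\neq0\}\subset\overline\Omega$ meets $\p\Omega$. The other
hypotheses of Lemma \ref{six} follow from Proposition \ref{dich}(b), after a
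linear change of variables and division by a multiple of $|x|$. So $v$ has six
zeros on $\p\Omega$, a contradiction.

\step2 \emph{Large data.} For any solution $u$, consider the section $S_h(0)$
for which $R$ is half the radius of $B$. By \eqref{S1}, $h\leq C$. If $e$ is not
thin, this section contains $\pm c_0e$, and hence
\begin{equation}\label{flat}
u(c_0e)+u(-c_0e)-2u(0)\leq C .
\end{equation}
The constants $c_0$ and $C$ do not depend on the boundary data.

Let $\vpi_j$ be bounded in $C(\p\Omega)$. Let $\psi_j\in E$ satisfy
$\|\psi_j\|_\infty\to\infty$ and $\psi_j/\|\psi_j\|_\infty\to\psi$. Suppose that
$e_j\to e$ and that $e_j$ is not thin for $u_j=u_{\vpi_j+\psi_j}$. We claim:
\begin{equation}\label{chord}
\parbox{0.8\textwidth}{every supporting plane $l$ at $0$ of the convex envelope
$\Gamma$ of $\psi$ touches $\psi$ exactly at the two ends of the chord of
$\Omega$ through $0$ parallel to $e$.}
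\end{equation}
Indeed, $u_j$ differs from the convex envelope of its boundary values by a
bounded amount, so $u_j/\|\psi_j\|_\infty\to\Gamma$. By \eqref{flat}, $\Gamma=l$
on $[-c_0e,c_0e]$. The set $\{\Gamma=l\}$ is the convex hull of the zeros of
$\psi-l\geq0$ on $\p\Omega$. These zeros are multiple, so by Lemma \ref{four}
there are at most two. This proves \eqref{chord}.

\step3 \emph{Existence.} Suppose that $u_{\vpi+\psi}$ is smooth near $0$ for all
$\psi\in E$. Let $\nu(\psi)\in\rr P^1$ be its only direction which is not thin.
The map $\nu$ has a closed graph, so it is continuous, and it lifts to a
continuous function $\tilde\nu:E\to\rr$. The odd function
$\tilde\nu(\psi)-\tilde\nu(-\psi)$ has a zero on every circle about the origin.
Thus there are $\psi_j\to\infty$ with $\nu(\psi_j)=\nu(-\psi_j)$.

Apply \eqref{chord} to a subsequence of $\psi_j$ and of $-\psi_j$. We obtain
$\psi\in E\setminus\{0\}$ and affine functions $l\leq\psi\leq l'$ on $\p\Omega$
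which agree at both ends of a chord through $0$. Then $l'-l$ is nonnegative in
$\Omega$ and vanishes at $0$. So $l=\psi=l'$, contrary to Lemma \ref{four}.

\step4 \emph{Continuity.} The data which are singular at $0$ form a closed set.
If $u_{\vpi_j+\psi_j}$ is singular at $0$ and $\vpi_j$ is bounded, then $\psi_j$
is bounded. Otherwise \eqref{chord} would hold, along a subsequence, for every
direction $e$. Together with uniqueness, this gives continuity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The singular data form a closed set which meets each plane $\vpi+E$ in finitely
many points. For the other data, $D^2u\neq0$ at each zero of $k$ by
Proposition \ref{dich}(c). The Gevrey regularity follows from
\cite[Theorem 1.1]{CLX} with $\ell=n=1$ near the zeros, and from \cite{Fri}
elsewhere.
\end{proof}

\section{Generic smoothness for the Weyl problem}\label{s4}

We use the following classical theorems of Alexandrov \cite{Ale} and Pogorelov
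\cite{Pog}.
\begin{itemize}
\item A smooth metric with $K\geq0$ on $S^2$ is realized by a closed convex
surface. So is the double of a smooth disc with $K\geq0$, $K\not\equiv0$, whose
boundary has positive geodesic curvature.
\item Every isometry between closed convex surfaces extends to an isometry of
$\rr^3$. If convex surfaces converge, so do their metrics. Hence the
realization depends continuously on the metric, up to isometries of $\rr^3$.
\item The realization is smooth where the metric is smooth and $K>0$. The area
of the spherical image of a set equals its intrinsic curvature.
\end{itemize}
A closed smooth immersed surface with $K\geq0$ is embedded and convex \cite{CL}.
So a metric has a smooth isometric embedding exactly when its convex
realization $X:S^2\to\rr^3$ is smooth.

Let $p$ be a nondegenerate zero of $K$, with $X(p)=0$. Near this point the
surface is the graph of a Lipschitz convex function $u$. Let
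$\Psi(x)=X^{-1}(x,u(x))$, read in a chart $\xi$ centered at $p$. This is a
bi-Lipschitz isometry from $G=I+\nabla u\otimes\nabla u$ to $g$, and $u$ is an
Alexandrov solution of
\begin{equation}\label{graph}
\det D^2u=k,\qquad k=K(\Psi)(1+|\nabla u|^2)^2 .
\end{equation}
As $k\approx|x|^2$, the function $u$ is strictly convex and $C^{1,\gamma}$ for
some $\gamma>0$ \cite{Caf2}. Next, $\Delta_G\Psi^l=(\Delta_g\xi^l)\circ\Psi$ is
bounded, so the Schauder estimates in divergence form give
$\Psi\in C^{1,\gamma}$. Therefore $k$ satisfies \eqref{H} and $k=Q+o(|x|^2)$.
Away from the origin we also have
\begin{equation}\label{christ}
\p_{ij}\Psi^l=\frac{u_{ij}u_m}{1+|\nabla u|^2}\p_m\Psi^l
-\Gamma_{ab}^l(\Psi)\,\p_i\Psi^a\p_j\Psi^b ,
\end{equation}
where $\Gamma^l_{ab}$ are the Christoffel symbols of $g$.

Suppose that metrics converge smoothly near $p$, with zeros of curvature
tending to $p$, and that their realizations converge uniformly to $X$. Since
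the limit $u$ is strictly convex, the above estimates are uniform. So the
realizations converge in $C^1$ near $p$. By \cite{Caf1}, \eqref{christ} and the
Schauder estimates, they converge smoothly on compact subsets of a punctured
neighborhood of $p$.

\begin{lem}\label{weylthin}
The map $X$ is smooth near $p$ if and only if $u$ has a thin direction.
\end{lem}

\begin{proof}
One implication is Proposition \ref{dich}(b). If $e_2$ is thin, then $D^2u$ is
bounded, and so is $D^2\Psi$ by \eqref{christ}. Use the variables of
\eqref{leg} and put $V=(s,t,z,\Psi,D\Psi)$. Then
$\kappa=K(\Psi)(1+z^2+t^2)^2\geq cs^2$ is a sum of two squares of smooth
functions of $V$. Since $w_t\geq c$, formulas \eqref{leg} and \eqref{christ}
express $\nabla V$ as a smooth function of $V$ and $\nabla w$. Theorem
\ref{quasi}, applied at the point $(0,u_2(0))$, shows that $u$ and $\Psi$ are
smooth.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weyl}]
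Let $g_j\to g$ in $\mathcal M$, where $X$ is smooth, and let $p_j\to p$ be zeros
of the curvature of $g_j$. The graph functions $u_j$, centered at $p_j$,
converge uniformly to $u$, and \eqref{H} holds with fixed constants. Thinness
is an open condition, so by Lemma \ref{weylthin} the realization of $g_j$ is
smooth at $p_j$ for large $j$. This proves the first assertion.

For the second, let $g\in\mathcal M$ and suppose that $X$ is singular at $p$.
We shall bend a small cap around $p$.

\step1 Choose the tangent plane at $X(p)$ to be horizontal. For small $h$, the
domain $\omega=\{u<h\}$ has smooth boundary of positive curvature. Let $\psi$ be
the function $f_3$ of Lemma \ref{four} for $\omega$, extended smoothly to the
plane. Let $D_\tau\subset S^2$ be the closed disc corresponding to
$\{u\leq h+\tau\psi\}$. For small $\tau\neq0$,
\begin{equation}\label{plane}
\text{the curve $X(\p D_\tau)$ meets every plane in at most four points.}
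\end{equation}
Indeed, a nonzero affine function on $\rr^3$ restricts on this curve to a
nontrivial combination of $1,x_1,x_2,\psi$. If such combinations had five zeros
for a sequence $\tau\to0$, a normalized limit would contradict Lemma
\ref{four}.

The curve $\p D_0$ has positive geodesic curvature, and so has $\p D_\tau$ for
small $\tau$. Realize the double of $D_\tau$ as a convex surface. The
involution exchanging its halves extends to an isometry of $\rr^3$ which fixes
the seam, so it is a reflection. We obtain an isometric map $X_\tau$ of
$D_\tau$ onto a convex cap which lies below the plane $\{x_3=h\}$ and has its
boundary in that plane. We can normalize it so that $X_\tau\to X$ as
$\tau\to0$. At interior points the inner normal satisfies
$N_\tau\cdot e_3>0$. Otherwise the segment from the point to its mirror image
would lie on the surface, whereas $K>0$ in $D_\tau\setminus\{p\}$.

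\step2 We claim that $X_\tau$ is smooth near $p$ for small $\tau\neq0$. Suppose
that it is not. Let $Z_\tau=X_\tau\cdot e_3$. As $dZ_\tau(p)\to0$, there are a
unit vector $e$ close to $e_3$ and a constant $c$ such that $Z=X\cdot e+c$ has
the same value and differential at $p$ as $Z_\tau$. The covariant Hessian of
$Z$ is $(N\cdot e)\,\mathrm{II}$, where $\mathrm{II}$ is the second fundamental
form, and similarly for $Z_\tau$. So in the interior of
$D_\tau\setminus\{p\}$ both Hessians are positive definite, and both functions
solve the Darboux equation
\[
\det(\nabla^2Z)=K\det g\;(1-|\nabla Z|^2).
\]
Their difference $v=Z_\tau-Z$ therefore solves the elliptic equation
\begin{equation}\label{darb}
\tfrac12\big(\cof\nabla^2(Z_\tau+Z)\big)^{ij}(v_{ij}-\Gamma_{ij}^lv_l)
+K\det g\;\langle\nabla(Z_\tau+Z),\nabla v\rangle=0 .
\end{equation}
By \eqref{plane}, $v$ has at most four zeros on $\p D_\tau$. By unique
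continuation it does not vanish identically near $p$. By the strong maximum
principle, and because $v(p)=0$, every component of $\{v\neq0\}$ meets
$\p D_\tau$.

Choose the chart so that $K=|\xi|^2+O(|\xi|^3)$. Lemma \ref{weylthin} and
Proposition \ref{dich}(b) apply to both surfaces. The maps $\Psi$ are $C^1$, so
each of $\nabla^2Z$ and $\nabla^2Z_\tau$ is a positive multiple of $D^2|\xi|^3$
up to $o(|\xi|)$. Hence $v$ is $C^{1,1}$ and $|\nabla v|\leq C|\xi|^2$. Equation
\eqref{darb}, divided by a multiple of $|\xi|$, has the form required in Lemma
\ref{six}. That lemma gives six zeros on $\p D_\tau$, a contradiction.

\step3 Let $\chi$ be a cutoff function with small support, equal to $1$ near
$p$. Replace $X$ by $\chi X_\tau+(1-\chi)X$, and do the same at the other
singular points. The new map is a smooth immersion. Its metric equals $g$
outside finitely many compact annuli on which $K>0$. On these annuli the map
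converges smoothly to $X$ as $\tau\to0$. The induced metrics therefore have the
required properties.
\end{proof}

\section{Stable singularities}\label{s5}

We deduce Theorem \ref{stable} from the following proposition, in which
$(U^{ij})$ is the inverse of $D^2U$.

\begin{prop}\label{profile}
For each $d\geq2$ there are a positive definite form $P$ of even degree
$\alpha$ and a convex function $U$ on $\rr^d$, homogeneous of degree
$\beta=2+\alpha/d$, with the following properties.
\begin{enumerate}
\item[(a)] Away from the origin $U$ is smooth and positive, and $\det D^2U=P$.
\item[(b)] $U(-v_0)\geq2U(v_0)$ for some unit vector $v_0$.
\item[(c)] There are $\mu>\beta$ and $C$ such that every solution of
$U^{ij}v_{ij}=0$ in $B_1\setminus\{0\}$ with $|v|\leq1$ satisfies
$|v-l|\leq C|x|^\mu$ for some affine function $l$.
\end{enumerate}
\end{prop}

Homogeneous solutions correspond to solutions of an $L_p$ Minkowski problem
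with $p=-d-\alpha$. For constant data, solutions near regular polytopes were
found in \cite{And,DWZ}. The new point is (c), which we obtain through the
choice of $P$.

\begin{proof}
Let $v_0,\dots,v_d$ be unit vectors with $v_i\cdot v_j=-1/d$ for $i\neq j$, and
let
\[
T=\{x:\ x\cdot v_i\leq1,\ 0\leq i\leq d\}.
\]
This is a regular simplex with vertices $-dv_i$. Denote its symmetry group by
$\mathcal G$ and its facets by $F_i\ni v_i$. We write $h_L$ for the support
function of a convex set $L$. For $\omega\in S^{d-1}$ let
$\varrho(\omega)=\min_i|\omega-v_i|$, and note that $h_T\geq1+c\varrho$ on the
sphere. Put $N=\alpha+d+1$. A small number $\delta>0$, depending only on $d$,
will be fixed in Step 3.

\step1 We construct $P$, invariant under $\mathcal G$, such that
\begin{equation}\label{conc}
\int_{S^{d-1}}\varrho^d\,Ph_T^{-N}\leq\Big(\frac\delta N\Big)^d\int_{S^{d-1}}Ph_T^{-N}.
\end{equation}
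Identify $v_0^\perp$ with $\rr^{d-1}$ and let $h_*(\xi)\approx|\xi|$ be the
support function of $F_0-v_0$. Polynomials are dense in $L^2$ of any measure on
$\rr$ with a finite exponential moment. So the indicator function of
$\{|\xi|\leq\delta/2\}$ is a limit of polynomials in $|\xi|^2$ in the space
$L^2((1+|\xi|^d)e^{-h_*}d\xi)$. Square a good approximation and add a small
constant. With $c_d=(1-d^{-2})^d$, we obtain a positive polynomial $q$ such that
\begin{equation}\label{limit}
\int|\xi|^dq(c_d|\xi|^2)e^{-h_*}d\xi<\delta^d\int q(c_d|\xi|^2)e^{-h_*}d\xi .
\end{equation}
Define
\[
Y(\omega)=\prod_{i=0}^d\big(1-(\omega\cdot v_i)^2\big),\qquad
P(x)=|x|^\alpha\,q\big(N^2Y(x/|x|)\big).
\]
For even $\alpha\geq(2d+2)\deg q$, this is an invariant positive definite form
of degree $\alpha$.

By symmetry it suffices to check \eqref{conc} on the radial projection of
$F_0$. There write $\omega=(v_0+\xi/N)/|v_0+\xi/N|$. As $\alpha\to\infty$,
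\[
N\varrho\to|\xi|,\qquad N^2Y\to c_d|\xi|^2,\qquad h_T^{-N}\to e^{-h_*}.
\]
Moreover $Y\leq\varrho^2$ and $h_T^{-N}\leq e^{-cN\varrho}$. By dominated
convergence, \eqref{limit} implies \eqref{conc} for large $\alpha$. We fix such
an $\alpha$.

\step2 Let $\mathcal C$ be the set of $\mathcal G$-invariant convex bodies $L$
with $(1+1/N)^{-1}T\subset L\subset T$. Their support functions form a compact
convex subset of $C(S^{d-1})$. For $L\in\mathcal C$, the measure
$Ph_L^{-N}d\omega$ is invariant, so its barycenter is $0$. By Minkowski's
existence and uniqueness theorem \cite{Sch}, there is a unique invariant convex
body $L'$ with $h_{L'}(v_i)=1$ whose surface area measure $S_{L'}$ is a multiple
of this measure.

We have $L'\subset T$. Averaging a point of $L'\cap F_i$ over the stabilizer of
$v_i$ gives $v_i\in L'$, and hence $B_{1/d}\subset L'$. The ratio
$h_L^{-N}/h_T^{-N}$ lies between $1$ and $3$, so \eqref{conc} yields
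\[
\int\varrho^d\,dS_{L'}\leq C(\delta/N)^d .
\]
Let $\Phi$ be the gauge function of $L'$. At almost every $y\in F_0$ we have
$\nabla\Phi(y)=\omega/h_{L'}(\omega)$, where $\omega$ is the outer normal of
$L'$ at $y/\Phi(y)$. The convex function $\Phi$ is invariant under the
reflection exchanging $v_0$ and $v_i$, and $y\cdot(v_0-v_i)>0$. Therefore
$\omega\cdot(v_0-v_i)\geq0$ for every $i\geq1$, that is,
$\varrho(\omega)=|\omega-v_0|$. So the gradient of $\Phi$ along $F_0$ has length
at most $d\varrho(\omega)$, and its norm in $L^d(F_0)$ is at most $C\delta/N$.
Since $\Phi(v_0)=1$, Morrey's inequality in dimension $d-1$ gives
\begin{equation}\label{near}
1\leq\Phi\leq1+\eta\quad\text{on }\p T,\qquad\eta=C_1\delta/N,
\end{equation}
where $C_1$ depends only on $d$.

If $C_1\delta\leq1$, then $L'\in\mathcal C$. The map $L\mapsto L'$ is
continuous, by uniqueness and the weak continuity of surface area measures.
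Schauder's theorem gives a fixed point $L$. Its support function $H$ solves
\[
\det(\nabla^2H+HI)=cPH^{-N}\quad\text{on }S^{d-1}.
\]
By the regularity theory for the Minkowski problem \cite{Caf1}, $\p L$ is
smooth with positive curvature. Put $U=H^\beta/\beta$. On the unit sphere,
\[
\det D^2U=(\beta-1)H^{d\beta-d+1}\det(\nabla^2H+HI),\qquad d\beta-d+1=N .
\]
So (a) holds after multiplying $P$ by a constant. Property (b) holds because
$H(v_0)=1$ and $H(-v_0)\geq d/(1+1/N)\geq3/2$.

\step3 The equation $U^{ij}v_{ij}=0$ is the Euler equation of
$\int U^{ij}v_iv_j\det D^2U\,dx$. In the variable $y=\nabla U(x)$ this integral
is $\int(D^2U^*)^{-1}(\nabla v,\nabla v)\,dy$, where $U^*=\Phi^{\beta'}/\beta'$
is the Legendre transform of $U$ and $\beta'=\beta/(\beta-1)$.

The tensor $\mathsf g=D^2\Phi/\Phi$ is invariant under dilations and its kernel
is radial. It therefore defines a Riemannian metric on the sphere of rays. With
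$\rho=\Phi(y)$ we have
\[
D^2U^*=(\beta'-1)\rho^{\beta'-2}d\rho^2+\rho^{\beta'}\mathsf g,\qquad
dy=\rho^{d-1}d\rho\,d\nu,
\]
where $\nu$ is a smooth positive measure on that sphere. Let $\Delta_L$ be the
Laplacian associated with the form $\int|\nabla f|_{\mathsf g}^2d\nu$ in
$L^2(\nu)$. Since $\rho=r^{\beta-1}$ with $r=H(x)$, the equation becomes
\begin{equation}\label{sep}
\frac{r^2v_{rr}}{\beta-1}+(d-1)rv_r+\Delta_Lv=0 .
\end{equation}
Let $0=\lambda_0<\lambda_1\leq\cdots$ be the eigenvalues of $-\Delta_L$. We
claim that
\begin{equation}\label{gap}
\lambda_{d+1}>d\beta .
\end{equation}

Use the facet $F_i$ as a chart. There $\mathsf g=D^2\Phi/\Phi$, with the
Hessian taken along $F_i$, and $\nu$ has density $\Phi^{-d}$. We apply the
Brascamp--Lieb inequality \cite{BL} on the convex set $F_i$ with the potential
$\Phi/\eta$; a similar device is used in \cite{DM}. It gives
\[
\inf_c\int_{F_i}(f-c)^2e^{-\Phi/\eta}\leq
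\eta\int_{F_i}(D^2\Phi)^{-1}(\nabla f,\nabla f)\,e^{-\Phi/\eta}.
\]
By \eqref{near}, the weight varies by a factor less than $3$, and
$1\leq\Phi\leq2$. Thus, if $f$ has $\nu$-mean zero on each of the $d+1$ facets,
\[
\int f^2d\nu\leq3\cdot2^d\eta\int|\nabla f|_{\mathsf g}^2d\nu .
\]
We fix $\delta$ so that $3\cdot2^dC_1\delta\leq1/2$. The max-min principle then
gives $\lambda_{d+1}\geq2N>2d+\alpha=d\beta$, which is \eqref{gap}.

The eigenvalue $\lambda_j$ gives solutions of \eqref{sep} of degree $\mu$, where
\[
\frac{\mu(\mu-1)}{\beta-1}+(d-1)\mu=\lambda_j .
\]
This equation has one negative root and one root $\mu_j\geq0$. Its left side
equals $d\beta$ at $\mu=\beta$, so $\mu_{d+1}>\beta$. The solutions
$1,x_1,\dots,x_d$ have degree less than $\beta$, and so they account for
$j=0,\dots,d$. Now expand $v$ in eigenfunctions. The negative roots do not
occur, since $v$ is bounded. Hence, for an affine $l$, the norm of $v-l$ in
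$L^2(\nu)$ at level $r$ is at most $Cr^{\mu_{d+1}}$. Elliptic estimates on
annuli give (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{stable}{\rm(i)}]
Let $\vpi_0=U|_{\p B_1}$. Fix $0<\theta<1/2$ such that
$C\theta^\mu\leq\theta^\beta/4$, with $C$ and $\mu$ as in (c). We claim that for
all small $\eps_1>0$, every convex solution of $\det D^2\bar u=P$ with
$|\bar u-U|\leq\eps_1$ in $B_1$ satisfies
\begin{equation}\label{improve}
|\bar u-U-l|\leq\tfrac12\eps_1\theta^\beta\quad\text{in }B_\theta
\end{equation}
for some affine $l$. Indeed, along any sequence with $\eps_1\to0$ the solutions
converge smoothly to $U$ on compact subsets of $B_1\setminus\{0\}$. So a
subsequence of $(\bar u-U)/\eps_1$ converges there to a function $v$ as in (c).
This gives \eqref{improve} on $\p B_\theta$, and then in $B_\theta$ by the
comparison principle.

Now let $|k-P|\leq\eps P$, and let $|u-U|\leq\eps_1$ on $\p B_1$. Let $\bar u$
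solve the equation with right side $P$ and the same boundary values as $u$. By
comparison, $|\bar u-U|\leq\eps_1$ and $|u-\bar u|\leq C\eps^{1/d}$. Choose
$\eps\leq\eps_1$ so that $C\eps^{1/d}\leq\eps_1\theta^\beta/2$. By
\eqref{improve}, the function $\theta^{-\beta}(u-l)(\theta x)$ satisfies the same
hypotheses as $u$.

By iteration there are affine functions $l_j$ with
$|u-U-l_j|\leq\eps_1\theta^{j\beta}$ in $B_{\theta^j}$. They converge to an
affine $l$, and $|u-U-l|\leq C\eps_1|x|^\beta$ near $0$, with $C$ independent of
$\eps_1$. For small $\eps_1$ we get
\[
\tfrac9{10}U\leq u-l\leq\tfrac{11}{10}U\quad\text{near }0.
\]
If $u$ were smooth, the first nonzero term in the Taylor series of $u-l$ would
be a positive definite form, hence even. This contradicts (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{stable}{\rm(ii)}]
Take $d=2$. Let $\Sigma\subset\rr^3$ be the zero set of a regularized maximum of
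the convex functions $U(x)-x_3$ and $|x|^2+x_3^2-1$, where $x\in\rr^2$. It is a
closed convex surface. It coincides with the graph of $U$ near $p=0$, and is
smooth with positive curvature elsewhere. Let $g_*$ be its metric and $K_*$ its
curvature.

The metric $I+\nabla U\otimes\nabla U$ is $C^2$. So near $p$ there are
isothermal coordinates $\xi=x+o(|x|)$, smooth away from $p$, in which
\[
g_*=e^{2\sigma}|d\xi|^2,\qquad\sigma\in C^1,\qquad-\Delta\sigma=f=(1+o(1))P(\xi).
\]
We use $\xi$ to define the smooth structure of $\Sigma$ at $p$.

Suppose that smooth metrics $g_j$, with curvatures $K_j$, satisfy
\begin{equation}\label{approx}
g_j\to g_*\ \text{ in }C^1,\qquad K_j/K_*\to1\ \text{ uniformly on }\Sigma\setminus\{p\}.
\end{equation}
Their realizations converge to $\Sigma$. The $C^{1,\gamma}$ estimates following
\eqref{graph} use only the doubling property of $k$, the strict convexity of
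the limit, and a $C^1$ bound for the metric. Hence $u_j\to U$ and
$\Psi_j\to\Psi$ in $C^1$ on a fixed disc, with $\Psi_j(0)=0$. The right sides
$k_j$ in \eqref{graph} then satisfy $k_j/P\to1$ uniformly. By part (i), after
rescaling, $g_j$ has no smooth isometric embedding for large $j$.

Such a sequence exists. Let $\chi$ be a cutoff function in the chart, equal to
$1$ near $0$. Let $n_j$ be the logarithmic potential with
$-\Delta n_j=\chi(j\xi)(P-f)$, and put $g_j=e^{2\chi n_j}g_*$. Then $n_j\to0$ in
$C^1$, and smoothly away from $0$. Near $0$ we have $-\Delta(\sigma+n_j)=P$, so
$g_j$ is smooth, and \eqref{approx} holds.

One of these metrics has the property required of $g_0$. Otherwise each $g_j$
would be a $C^\infty$ limit of smoothly embeddable metrics whose curvature
vanishes to order $\alpha$ at $p$. A diagonal sequence of these would satisfy
\eqref{approx}, a contradiction.
\end{proof}

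\section{Technical lemmas}\label{s6}

It remains to prove Lemmas \ref{comm}, \ref{thin}, \ref{liouville} and
\ref{six}.

\begin{proof}[Proof of Lemma \ref{comm}]
The function $R_m$ is multilinear in $f$ and in $m$ copies of $a$. Split each of
these into a low frequency part, with spectrum in $\{|\xi|\leq2^{j-3}\}$, and a
high frequency part. All parts are Lipschitz uniformly in $j$, and the high
parts have $L^2$ norm at most $C2^{-j\sigma}$.

The term with only low parts vanishes, because $\Delta_j$ annihilates a product
of at most three of them. If a copy of $a$ is high, we estimate its difference
in $L^2$, any other difference by $C|y|$, and the derivative of $f$ in
$L^\infty$. If only $f$ is high, we integrate by parts in $y$. The new kernel is
bounded by $C(|\nabla\zeta_j||y|^m+|\zeta_j||y|^{m-1})$, whose integral is
$C2^{-j(m-1)}$. Each case gives the stated bound.
\end{proof}

\begin{proof}[Proof of Lemma \ref{thin}]
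As in \cite{DS}, we compare $u$ in an eccentric section with a solution whose
right side depends on one variable. Take $e=e_2$ and put
\[
\eps=b/R,\qquad
\delta(y)=y^{-2}\big(u(x_0+ye)+u(x_0-ye)-2u(x_0)\big).
\]

\step1 We show that, for small $\eps$, there is a number $m\approx h/b^2$ such
that
\begin{equation}\label{onestep}
\Big|\frac{\delta(b\eta)}m-1\Big|\leq C\big(\eta^{\gamma_1}+\eps^{\gamma/2}\eta^{-2}\big),
\qquad0<\eta\leq c,
\end{equation}
where $\gamma_1>0$ depends only on $A$ and $\gamma$.

Let $a$ be the length of the projection of $S$ on the first axis. By \eqref{S1}
and John's lemma, there is a map $\Lambda(s,y)=x_0+(as,\sigma s+by)$ such that
$B_c\subset\tilde S=\Lambda^{-1}S\subset B_C$. Also $h\approx abR$. The function
$\tilde u=h^{-1}(u-l)\circ\Lambda$ solves
$\det D^2\tilde u=\tilde k=(ab/h)^2k\circ\Lambda$. By \eqref{H},
\[
|\tilde k(s,y)-\tilde k(s,0)|\leq C\eps^\gamma,\qquad
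\tilde k(s,0)\approx q_0(s)=R^{-2}|\Lambda(s,0)|^2 .
\]
Here $q_0$ is a nonnegative quadratic polynomial with
$\sup_{[-1,1]}q_0\approx1$. Choose a smooth $q(s)$ with
$\eps^\gamma\leq q-\tilde k(\cdot,0)\leq2\eps^\gamma$. Let $\bar u$ solve
$\det D^2\bar u=q$ in $\tilde S$, with $\bar u=1$ on the boundary. Then $\bar u$
is smooth in $\tilde S$, and by comparison
\begin{equation}\label{close}
|\bar u-\tilde u|\leq C\eps^{\gamma/2}.
\end{equation}

For $|s|,|t|\leq2c_1$, with $c_1$ a small constant, the maximum in
$u^*(s,t)=\max_y(ty-\bar u(s,y))$ is attained in the interior of $\tilde S$. So
$u^*$ is smooth and bounded there, and $u^*_{ss}+q(s)u^*_{tt}=0$. The positive
function $u^*_{tt}$ solves the same equation. This is the linearized
Monge-Amp\`ere equation of the potential $q_1(s)+t^2/2$, where $q_1''=q$. As $q$
is comparable to the polynomial $q_0+\eps^\gamma$, the Harnack inequality and
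the H\"older estimate of Caffarelli and Guti\'errez \cite{CG} hold with uniform
constants; compare \cite{JX}.

By \eqref{S2} and \eqref{close}, we have $u^*(0,\pm c_1)\geq c$ and
$|u^*(0,0)|\leq C\eps^{\gamma/2}$. The second difference of $u^*$ at these three
points is thus comparable to $1$. By the Harnack inequality,
$u^*_{tt}\approx1$ for $|s|,|t|\leq3c_1/2$. So $u^*_{tt}(0,\cdot)$ has bounded
$C^{\gamma_1}$ norm on $[-c_1,c_1]$. By convexity, $u^*_t(0,\cdot)$ maps this
interval onto an interval containing $[-c,c]$. Hence
$\bar u_{yy}(0,\cdot)=1/u^*_{tt}$ is comparable to $1$ and bounded in
$C^{\gamma_1}$ on $[-c,c]$. With \eqref{close}, this gives \eqref{onestep} for
$m=hb^{-2}\bar u_{yy}(0,0)$.

\step2 Let $S'=S_{\theta h}(x_0)$, with corresponding quantities $a',b',R'$. We
show that $b'/R'\leq\eps/2$, if $\theta$ is a small constant and $\eps$ is small
in terms of $\theta$. The constants in this step do not depend on $\theta$.

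By \eqref{onestep} with $\eta\approx\theta^{1/2}$ and by \eqref{S1}, we have
$b'\approx\theta^{1/2}b$. Since $\theta h\approx a'b'R'$, it follows that
$a'R'\approx\theta^{1/2}aR$. The projection of $\Lambda^{-1}S'$ on the $s$-axis
is an interval containing $0$, of length $a'/a\geq\theta$. On it, the norm of
the affine map $\Lambda(\cdot,0)$ has supremum at least $c(a'/a)R$. Hence
\[
R'\geq c(a'/a)R-C\eps R\geq\tfrac c2(a'/a)R .
\]
So $R'^2\geq c\theta^{1/2}R^2$, and $b'/R'\leq C\theta^{1/4}\eps\leq\eps/2$.

\step3 Let $b_j,R_j,m_j$ belong to the section $S_{\theta^jh}(x_0)$. By Step 2,
$b_j/R_j\leq2^{-j}\eps_0$. By convexity, $\theta b_j\leq b_{j+1}\leq b_j$. Put
$\eta_j=(2^{-j}\eps_0)^{\gamma/8}$. Applying \eqref{onestep} to two consecutive
sections, we get
\[
\Big|\frac{\delta(b_{j+1}\eta_j)}{m_i}-1\Big|\leq C(\eta_j^{\gamma_1}+\eta_j^2),
\qquad i=j,\ j+1 .
\]
The right sides have a small sum if $\eps_0$ is small. So $m_j$ converges to a
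limit comparable to $m_0\approx h/b^2$. Since $u$ is $C^2$ near $x_0$, this
limit is $u_{ee}(x_0)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{liouville}]
The rescalings $u_r(x)=r^{-3}u(rx)$ form a precompact family whose limits are
strictly convex solutions. By interior estimates, $u$ is smooth away from $0$
and $D^2u\approx|x|I$.

\step1 Suppose that $u$ is homogeneous. This case is contained in the
classification of Andrews \cite{And}, and we include a short proof. Write
$u=h(\theta)^3U_0$. Then $h''+h=h^{-5}$, and
$\mathcal E=h'^2+h^2+\frac12h^{-4}$ is constant. We find
\[
(h^2)''=2\mathcal E-4h^2+h^{-4},\qquad(h^3)''=6\mathcal Eh-9h^3 .
\]
So the functions $f=(h^2)'$ and $\tilde f=(h^3)'$ solve
\[
f''+(4+2h^{-6})f=0,\qquad\tilde f''+(9-2\mathcal Eh^{-2})\tilde f=0 .
\]
They have the same zeros. If $h$ is not constant, these zeros are simple, so
their number on the circle is even. By Sturm's comparison theorem it is larger
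than $4$ and smaller than $6$. This is impossible, so $h=1$.

\step2 In general we use a smoothed form of the monotonicity formula of Collins
and Tong \cite{CT}. Put $y=\nabla u$, $M=D^2u$, $\phi=x\cdot y\approx|x|^3$, and
\[
J_u(\lambda)=\lambda^{4/3}\int_{\rr^2}e^{-\lambda\phi}|x|^2dx\approx1 .
\]
Let $\langle f\rangle$ denote $\lambda$ times the average of $f$ with respect to
$e^{-\lambda\phi}|x|^2dx$. We have $\nabla\phi=y+Mx$,
$\operatorname{div}(|x|^2x)=4|x|^2$ and
$\operatorname{div}(|x|^2M^{-1}y)=2|x|^2$. Integration by parts gives
\[
\langle\phi+Mx\cdot x\rangle=4,\qquad\langle\phi+M^{-1}y\cdot y\rangle=2 .
\]
Therefore
\[
\lambda\frac{d}{d\lambda}\log J_u=\frac43-\langle\phi\rangle
=\frac19\big\langle M^{-1}(Mx-2y)\cdot(Mx-2y)\big\rangle\geq0 .
\]
If $J_u$ is constant, then $Mx=2y$, so $u$ is homogeneous and $u=U_0$ by Step 1.

Since $J_{u_r}(\lambda)=J_u(\lambda r^{-3})$, every limit of $u_r$ as $r\to0$ or
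$r\to\infty$ has constant $J$, and so equals $U_0$. The monotone function $J_u$
thus has the same limit at $0$ and at $\infty$. It is constant, and $u=U_0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{six}]
We first describe the zero set near the origin.

\step1 The function $f=v_1-iv_2$ satisfies $|f_{\bar z}|\leq q|f_z|+C|f|$ near
$0$, with $q<1$. By the representation theorem of Bers and Nirenberg \cite{BN},
$f=e^\omega F\circ\chi$. Here $\omega$ is continuous, $F\not\equiv0$ is
holomorphic, and $\chi$ is quasiconformal with $\chi(0)=0$. Let $j\geq1$ be the
order of $F$ at $0$. Then $|\nabla v|\approx|\chi|^j$, and $\nabla v$ has winding
number $-j$ on small circles.

Put $m(r)=\max_{|x|=r}|\nabla v|$ and $v^{(r)}(x)=v(rx)/(rm(r))$. Quasiconformal
maps are quasisymmetric \cite{AIM}, so there are constants $C,N$ with
\[
C^{-1}\min(|x|^N,|x|^{1/N})\leq|\nabla v^{(r)}(x)|\leq C\max(|x|^N,|x|^{1/N})
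\]
as long as $r$ and $r|x|$ are small. By $W^{2,p}$ estimates, every sequence
$r\to0$ has a subsequence along which $v^{(r)}$ converges in
$C^1_{\rm loc}(\rr^2\setminus\{0\})$. The limit $\bar v$ obeys the same bounds,
tends to $0$ at the origin, and solves
\[
\bar v_{rr}+2r^{-1}\bar v_r+2r^{-2}\bar v_{\theta\theta}=0 .
\]
So $\bar v$ is a finite sum of terms $c_nr^{\mu_n}\cos(n\theta-\theta_n)$, where
$n\geq1$, $\mu_n>0$ and $\mu_n(\mu_n+1)=2n^2$. The gradient of such a term has
winding number $1-n$. But $\nabla\bar v$ has winding number $-j$ on all circles,
small and large. Hence there is exactly one term, with $n=j+1$.

It follows that $m(r/2)/m(r)\to2^{1-\mu_n}$ as $r\to0$. Since $m(r)\leq Cr^2$, we
get $\mu_n\geq3$. Thus $2n^2\geq12$, and $n\geq3$. It also follows that $v$ has
exactly $2n$ zeros, all simple, on each small circle. So its zero set divides a
neighborhood of $0$ into $2n\geq6$ sectors, in which the sign of $v$ alternates.

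\step2 We finish with the argument of Rad\'o's lemma. Suppose that two sectors
lie in one component of $\{v\neq0\}$. They can then be joined by a Jordan curve
through $0$ which otherwise stays in that component. This curve encloses a
sector of the opposite sign, whose component cannot meet $\p D$. This
contradicts the hypothesis.

So the sectors lie in distinct components. We can join $0$ to $\p D$ through
each of them, by arcs which meet only at $0$. The ends of these arcs have the
same cyclic order on $\p D$ as the sectors have at $0$. Hence $v$ changes sign at
least six times on $\p D$.
\end{proof}

\end{document}
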